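\documentclass{amsart}

\usepackage[a4paper, total={5.5in, 8in}]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{corc}{Corollary C}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Gal}{Gal}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\sC}{\mathsf C}
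\newcommand{\sL}{\mathsf L}

\begin{document}

\title{Torsion in the Vassiliev tower}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the group of knots modulo $n$-equivalence contains any given finite abelian group once $n$ is large. Hence, at every prime, there are knot invariants of finite degree $n$ which are not determined by the Kontsevich integral up to degree $n$, and the Vassiliev tower does not split. The invariants come from cyclic branched covers. The knots which they detect are built from a Sen operator of the Galois action on the pure braid group.
\end{abstract}
\maketitle

Two oriented knots in $S^3$ are \emph{$n$-equivalent} if no finite type invariant of degree $\leq n$, with values in any abelian group, tells them apart. The equivalence classes form a finitely generated abelian group $G_n$ under connected sum \cite{Gusarov,Habiro}, and the Kontsevich integral computes $G_n\otimes\QQ$. The purpose of this paper is to prove that the Kontsevich integral misses a large torsion subgroup.

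\begin{thma}
Let $p$ be a prime and $k\geq 1$. There are integers $a_n$, with $a_n/n\to 1/(p-1)$, such that $G_n$ has a subgroup isomorphic to $(\ZZ/p^{a_n})^k$.

In particular, every finite abelian group embeds in $G_n$ for all sufficiently large $n$.
\end{thma}

Let us place this result in context. The groups $G_n$ form the \emph{Vassiliev tower}
\[
\dots\to G_n\to G_{n-1}\to\dots\to G_1 .
\]
The kernel of $G_n\to G_{n-1}$ is a quotient of a group $\cA^I_n$ of indecomposable Feynman diagrams, and Kontsevich's theorem gives an isomorphism
\begin{equation}\label{eq:splitting}
G_n\otimes R\cong\bigoplus_{s\leq n}\cA^I_s\otimes R
\end{equation}
for $R=\QQ$; see \cite{BarNatan,CT}. Whether anything is lost by working rationally is one of the oldest questions of the subject. The standard conjecture is that the graded quotients of the Vassiliev filtration are torsion-free \cite[Section 2.1]{Ohtsuki}. The kernel of $G_n\to G_{n-1}$ embeds in the $n$-th of these quotients \cite{Habiro}, so Theorem A disproves this conjecture at every prime.

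Torsion was known in neighbouring theories. There is $2$-torsion for string links and for homology cylinders \cite{CST}, and Nozaki, Sato and Suzuki found $3$-torsion for homology cylinders \cite{NSS}. To our knowledge none had been found in the groups $G_n$.

\medskip
The torsion is detected by explicit invariants. For a knot $K$, let $\widetilde K$ be its preimage in the $p$-fold cyclic cover of $S^3$ branched along $K$. This cover is a rational homology sphere, so $\widetilde K$ has an LMO invariant. We write $\tilde z(K)$ for its logarithm, normalized as in Section \ref{sec:covers}.

\begin{thmb}
Let $p$ be a prime, and let $\ell$ be a $\QQ_p$-valued linear form on diagrams which vanishes in high degrees. After multiplying $\ell$ by a power of $p$, the additive invariant $\ell\circ\tilde z$ takes values in $\ZZ_p$, and for every $m$ its reduction modulo $p^m$ has degree $\leq m(p-1)$.

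The form $\ell$ can be chosen so that, for all large $m$, this reduction is non-zero on a knot whose Kontsevich integral agrees with that of the unknot in degrees $\leq m(p-1)$.
\end{thmb}

Our starting point is the work of Boavida de Brito and Horel \cite{BH}. They let the Grothendieck--Teichm\"uller group act on the Goodwillie--Weiss tower of the space of knots and, using results of \cite{BCKS,Kosanovic}, they deduce that \eqref{eq:splitting} holds for $R=\ZZ_{(p)}$ when $n\leq p+1$. Some restriction on $n$ turns out to be necessary.

\begin{corc}
For every prime $p$, infinitely many of the surjections $G_n\otimes\ZZ_{(p)}\to G_{n-1}\otimes\ZZ_{(p)}$ have no section. For all large $n$, there is no isomorphism \eqref{eq:splitting} with $R=\ZZ_{(p)}$.
\end{corc}

Galois symmetries are also the source of our torsion classes. The difficulty is to produce a knot which is not $n$-trivial although all its rational invariants of degree $\leq n$ vanish. These invariants are not understood, so they have to be killed by an exact identity between diagrams. Any diagram is the Kontsevich integral, up to degree $n$, of a rational combination of knots. But denominators as large as $p^{n/(p-1)}$ are useless here, because clearing them kills the invariants of Theorem B. We show that certain diagrams on three strands can be realized by braids with denominators $p^{o(n)}$ (Theorem \ref{thm:sen}). They come from powers of a Gaudin Hamiltonian, which is the geometric Sen operator of the fundamental group of $\mathbb P^1\smallsetminus\{0,1,\infty\}$. This operator is the Higgs field of Faltings's $p$-adic Simpson correspondence \cite{Faltings,Camargo}.

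We splice knots into these braids to obtain homology cylinders over the torus, on which the LMO invariant takes values in an algebra of differential operators. We then exhibit a second order operator, built from such cylinders, which equals the multiplication by a function. Passing to the $p$-fold cover divides the first by $p$ and multiplies the second by $p$. The difference gives the torsion (Theorem \ref{thm:main}).

The idea that branched covers may see more than the Kontsevich integral is suggested by earlier work. Kricker \cite{Kricker} studied their LMO invariants on $n$-trivial knots. Garoufalidis and Kricker \cite{GK} computed these invariants from a rational lift of the Kontsevich integral, and Patureau-Mirand \cite{PM} showed that the ``hair map'', which turns this lift into the Kontsevich integral, is not injective. Our gluing formulas are in the spirit of \cite{BL,MM}.

We do not determine the first degree in which $p$-torsion occurs. Nor do we produce two knots with the same Kontsevich integral in all degrees.

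\section{Branched covers}\label{sec:covers}

The prime $p$ is fixed from now on. Diagrams have coefficients in $\QQ_p$, and we allow infinite sums and components without legs. A series of diagrams without legs is called a \emph{constant}. By a \emph{vertex} we mean an internal trivalent vertex, and $\equiv_n$ denotes congruence modulo diagrams with more than $n$ vertices.

Let $\cB$ be the algebra of unitrivalent diagrams. We read an element $f\in\cB$ as an invariant function of a point $x$ in a metrized Lie algebra. The gradient $\nabla f$, the Hessian $H_f$ and the operator $b=\ad x$ are then diagrams with one or two extra legs. Unless a Lie algebra is specified, formulas written in this language are identities between diagrams. For instance, $b$ commutes with every diagram with two extra legs, and
\begin{equation}\label{eq:invariance}
b\,\nabla f=0,\qquad b\,H_f=\ad\nabla f .
\end{equation}
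We write $\Delta$ for the Laplacian and $E$ for the Euler operator, which counts legs. We put
\[
v(t)=\log\frac{\sinh (t/2)}{t/2},\qquad V=\tfrac12\tr v(b),\qquad \Omega=e^V .
\]

Let $\chi$ be the symmetrization map from $\cB$ to diagrams on a circle, and let $\Upsilon=\chi\circ\Omega(\partial)$. To \emph{colour} a circle by $f$ is to apply $\chi^{-1}$ to it and to glue the resulting legs to those of $f$ in all possible ways. We write $\tr e^x$ for a circle carrying the exponential of a leg $x$. Colouring this circle by $f$ gives back $f$. The Kontsevich integral of framed links is denoted by $Z$.

\begin{thm}[Bar-Natan--Le--Thurston \cite{BLT}, see also \cite{BL}]\label{thm:wheels}
The following statements hold, also for invariant functions with values in diagrams on further circles.
\begin{enumerate}
\item The map $\Upsilon$ is an isomorphism of algebras.
\item The unknot has invariant $\nu=\chi(\Omega)$, and $f(\partial)\Omega$ is a constant times $\Omega$ for every $f\in\cB$.
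\item Colouring one component of the Hopf link by $f$ gives $\nu\,\Upsilon(f)$.
\end{enumerate}
\end{thm}

We extend $Z$ to links in rational homology spheres by the \AA rhus integral \cite{BGRT,BL}. Recall the recipe. Given a surgery link $C$, one multiplies the Kontsevich integral by $\nu$ on each component of $C$ and applies $\chi^{-1}$. One removes the struts with both ends on $C$, and glues the remaining $C$-legs in pairs using minus the inverse of the linking matrix. Finally one multiplies by a constant with leading term $1$.

For a null-homologous knot $K$ with the zero framing, define $f_K\in\cB$ by
\[
Z(K)=\nu\,\Upsilon(f_K).
\]
Then $f_K$ has no struts, and $\log f_K$ is the connected part of $f_K$. Let $z(K)$ be obtained from $\log f_K$ by discarding the constant. For a knot in an integral homology sphere we put $\tilde z(K)=z(\widetilde K)$. Both $z$ and $\tilde z$ are additive. Kontsevich's theorem says that the part of $z$ of degree $\leq n$ is injective on $G_n\otimes\QQ_p$. This part involves only diagrams with at most $2n$ vertices.

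\begin{prop}\label{prop:continuity}
Let $\ell:\cB\to\QQ_p$ be a linear form vanishing on diagrams with more than $d$ vertices. There is a number $c$ such that, for all $n\geq0$, the value of $\ell\circ\tilde z$ on any singular knot with $n$ double points has $p$-adic valuation at least $n/(p-1)-c$.
\end{prop}

\begin{proof}
Let $K_S$, for $S\subset\{1,\dots,n\}$, be the resolutions of the singular knot. Place a crossing circle at each double point, and further crossing circles which unknot $K_\emptyset$. After unknotting, we get an unknot $U$ and a $\pm1$-framed link $C$ such that all linking numbers between distinct components of $U\cup C$ vanish. The knot $K_S$ is obtained from $U$ by surgery on the sublink $C_S$ which omits the $i$-th circle for $i\in\{1,\dots,n\}\smallsetminus S$. Therefore $\widetilde K_S$ is obtained from the unknot $\widetilde U$ by surgery on the preimage $\widetilde C_S$ of $C_S$, and $\widetilde U$ has linking number zero with every component of $\widetilde C$.

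Let $\Lambda_S$ be the linking matrix of $\widetilde C_S$. We extend $\Lambda_S^{-1}$ by zero to a matrix indexed by all components of $\widetilde C$. Deleting a component of a link has the effect of discarding the diagrams which touch it. So the recipe above expresses $\ell\tilde z(K_S)$ as a polynomial in the entries of $\Lambda_S^{-1}$ whose coefficients do not depend on $S$. A diagram without struts and with at most $d$ vertices has at most $3d$ legs. Hence this polynomial has degree at most $3d/2$, and it only involves the Kontsevich integral of $\widetilde U\cup\widetilde C$ in degrees $\leq 2d$. The latter is assembled from a fixed rational associator, so the coefficients have denominators bounded in terms of $\ell$ alone.

The deck group makes the linking matrix of $\widetilde C$ a matrix over $\ZZ[t]/(t^p-1)$. At $t=1$ it becomes the linking matrix $D$ of $C$, which is diagonal with entries $\pm1$. Write it as $D(1-Q)$, where $Q$ has entries in the ideal $\mathfrak a=(t-1)$. Since $(t-1)^p\in p\,\mathfrak a$, the coefficients of an element of $\mathfrak a^j$ have valuation at least $j/(p-1)-1$. If $\pi_S$ is the projection onto the components of $C_S$, then
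\[
\Lambda_S^{-1}=\sum_{j\geq0}(\pi_SQ)^j\pi_S D ,
\]
and the series converges $p$-adically. Its $j$-th term is a polynomial of degree at most $j+1$ in the indicator function of $S$. The alternating sum over $S$ kills polynomials of degree less than $n$. Applied to a product of $m$ entries of $\Lambda_S^{-1}$, it therefore gives a number of valuation at least $(n-m)/(p-1)-m$. As $m\leq 3d/2$, we are done.
\end{proof}

Our constructions will produce knots in homology spheres. The next proposition brings them back to $S^3$.

\begin{prop}\label{prop:transfer}
For every knot $K$ in an integral homology sphere $M$ and every $n$, there is a knot $K'\subset S^3$ with $z(K')\equiv_n z(K)$ and $\tilde z(K')\equiv_n\tilde z(K)$.
\end{prop}

\begin{proof}
A $Y_{n+1}$-surgery is a surgery along a tree clasper with $n+1$ nodes. It does not change $Z$ modulo $\equiv_n$. Indeed, its effect is an alternating sum over $n+1$ replacements of a trivial tangle by a Borromean tangle in a surgery link \cite{GGP}. Each replacement preserves the linking matrix and contributes at least one vertex.

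Homology spheres modulo $Y_{n+1}$-surgery form a group under connected sum \cite{Habiro,GGP}. So there is a homology sphere $M'$ such that a sequence of $Y_{n+1}$-surgeries turns $M\# M'$ into $S^3$. Passing from $M$ to $M\# M'$ changes neither $z(K)$ nor $\tilde z(K)$. A clasper and a Seifert surface of $K$ are both thickened graphs, so each clasper may be isotoped off the surface. It then lifts to $p$ disjoint claspers of the same kind in the branched cover. We take $K'$ to be the image of $K$ under these surgeries.
\end{proof}

\section{A Sen operator on the pure braid group}

Let $\Pi_0$ be the fundamental group of $\CC\smallsetminus\{0,1\}$, freely generated by the usual loops $\gamma_0$ and $\gamma_1$. A Drinfeld associator $\Phi$ over a field $k$ of characteristic zero gives an isomorphism $Z_\Phi$ from the completed group algebra of $\Pi_0$ to $k\langle\!\langle e_0,e_1\rangle\!\rangle$, with $Z_\Phi(\gamma_0)=\exp(e_0)$ and $Z_\Phi(\gamma_1)=\Phi^{-1}\exp(e_1)\Phi$.

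\begin{defn}
A linear map $\tau$ from $\QQ_p\langle\!\langle e_0,e_1\rangle\!\rangle$ to a $\QQ_p$-vector space is an \emph{admissible trace of order $n$} if it vanishes on commutators and in degrees $>n$, and if $\tau\circ Z_\Phi$ is the same function on $\Pi_0$ for all associators $\Phi$ over all extensions of $\QQ_p$. We denote this function by $\tau Z$.
\end{defn}

Write $[\theta^{-2}]$ for the coefficient of $\theta^{-2}$ in a Laurent series, and put
\[
\Gamma=[\theta^{-2}]\Big(e_0+\frac{e^\theta}{e^\theta-1}\,e_1\Big)^4 .
\]
Let $\Pi$ be the fundamental group of $Y=\{u\in\CC: u\neq0,\ u^p\neq1\}$. We consider the maps $Y\to\CC\smallsetminus\{0,1\}$ given by $h(u)=u^p$ and by $h_\zeta(u)=\zeta u$ for $\zeta^p=1$. They induce homomorphisms $\Pi\to\Pi_0$, well defined up to conjugation.

\begin{thm}\label{thm:sen}
There are integers $d_n=o(n)$ and elements $\eta_n\in p^{-d_n}\ZZ_p[\Pi]$ such that, for every admissible trace $\tau$ of order $n$,
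\[
\tau Z(h\,\eta_n)=p^2\tau(\Gamma),\qquad \tau Z(h_1\eta_n)=\tau(\Gamma),\qquad \tau Z(h_\zeta\eta_n)=0\quad\text{for }\zeta\neq1 .
\]
\end{thm}

The proof uses Sen theory over a field with imperfect residue field. Let $F$ be the completion of $\QQ_p(\zeta_p)(u)$ for the Gauss norm, and let $\sC$ be the completion of an algebraic closure of $F$. We fix a generator of $\ZZ_p(1)$.

\begin{thm}[Sen \cite{Sen}, Brinon \cite{Brinon}]\label{thm:brinon}
For every continuous finite-dimensional $\QQ_p$-representation $M$ of $\Gal_F$, there are $\sC$-linear endomorphisms $\varphi$ and $\Theta$ of $M\otimes\sC$ with the following properties.
\begin{enumerate}
\item They are natural in $M$, they obey the Leibniz rule on tensor products, and $[\varphi,\Theta]=\Theta$.
\item On $\QQ_p(1)$ we have $\varphi=1$. If the action factors through $\Gal_{\QQ_p(\zeta_p)}$, then $\Theta=0$.
\item On the Kummer extension of $\QQ_p$ by $\QQ_p(1)$ attached to $a\in F^\times$, the operator $\Theta$ sends a lift of $1$ to $d\log a/d\log u$.
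\item There is an integer $m$ such that every finite extension $F'/F$ admits an integer $c(F')$ with the following property. If $\Lambda\subset M$ is a stable lattice and $\Gal_{F'}$ acts trivially on $\Lambda/p^m\Lambda$, then $p^{c(F')}\Theta$ preserves $\Lambda\otimes\cO_{\sC}$.
\end{enumerate}
\end{thm}

The two operators describe the infinitesimal action of the Galois group of the extension of $F$ generated by the $p$-power roots of $1$ and of $u$. Property (3) is Hyodo's identification of $H^1(\Gal_F,\sC(1))$ with differential forms \cite{Hyodo}. What matters in (4) is that $m$ and $c(F')$ do not depend on $M$ or on its dimension. This is the standard Tate--Sen descent \cite[Proposition 3.2.6]{BC}; see \cite{AB} for the tower at hand and \cite{Camargo} for a version with Banach coefficients. It provides a basis of $\Lambda\otimes\cO_{\sC}$ in which the action is defined at a level of the tower depending only on $F'$, and $\Theta$ is a fixed multiple of the logarithm of a matrix close to $1$ in that basis.

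\begin{proof}[Proof of Theorem \ref{thm:sen}]
View $Y$ as a curve over $\QQ_p(\zeta_p)$ and choose a rational base point. The coordinate $u$ is an $F$-point of $Y$. Let $I$ be the augmentation ideal of $\QQ_p[\Pi]$. The algebra $\QQ_p[\Pi]/I^{n+1}$ is a Galois representation on which $\Theta=0$, by (2). The \'etale paths from the base point to $u$ span a free right module $M_n$ of rank one over this algebra, with a compatible action of $\Gal_F$. We choose a path as a generator. By the Leibniz rule, $\Theta$ commutes with right multiplications on $M_n\otimes\sC$. So it is the left multiplication by an element
\[
\vartheta\in\lim_n\ \sC[\Pi]/I^{n+1}.
\]

We first bound the denominators of $\vartheta$. The completed $\ZZ_p$-algebra of the pro-$p$ completion of $\Pi$ is a power series ring $\ZZ_p\langle\!\langle T_0,\dots,T_p\rangle\!\rangle$. Fix $j\geq1$, and give it the Gauss norm with $\|T_i\|=p^{-1/j}$. This norm defines the profinite topology. An element $\sigma\in\Gal_F$ acts on paths by $a\mapsto\gamma_\sigma\,\sigma(a)$, where $\gamma_\sigma$ is a continuous cocycle and $\sigma$ acts by a ring automorphism. Hence there is a finite extension $F'$ such that
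\[
\|\gamma_\sigma-1\|\leq p^{-m}\quad\text{and}\quad\|\sigma T_i-T_i\|\leq p^{-m}\|T_i\|\qquad\text{for }\sigma\in\Gal_{F'} .
\]
Let $\Lambda_n$ be the unit ball of $M_n$. Then $\Gal_{F'}$ acts trivially on $\Lambda_n/p^m\Lambda_n$, for all $n$ at once. By (4), the class of $\vartheta^4$ modulo $I^{n+1}$ lies in $p^{-4c(F')}\Lambda_n\otimes\cO_{\sC}$. It is therefore represented by an element of $p^{-4c(F')-\lfloor n/j\rfloor}\cO_{\sC}[\Pi]$. Since $j$ is arbitrary, it is represented by an element $\vartheta^{(4)}_n\in p^{-o(n)}\cO_{\sC}[\Pi]$.

Next, let $g$ be one of the maps $h$, $h_\zeta$. We repeat the construction for the curve $\mathbb P^1\smallsetminus\{0,1,\infty\}$, its standard tangential base point and the $F$-point $g(u)$. This gives modules $M'_n$ and an element $\vartheta'$. Paths between the two base points form a representation on which $\Theta=0$. So, by naturality and the Leibniz rule, $g(\vartheta)$ is conjugate to $\vartheta'$.

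On the completed group algebra of $\Pi_0$, the operator $\varphi$ is a derivation $\partial$ which acts as the identity on $H_1(\Pi_0)\otimes\sC$. By (1) and Tannaka duality, it lies in the Lie algebra of the Zariski closure of the Galois image. This image is contained in the Grothendieck--Teichm\"uller group \cite{Drinfeld,Ihara}. By \cite[Proposition 5.2]{Drinfeld}, there is thus an associator $\Phi$ over $\sC$ such that $Z_\Phi$ turns $\partial$ into the derivation which multiplies a word by its length.

On $M'_n\otimes\sC$ we have $\varphi(a)=\partial a+\varphi(1)a$, and $\varphi(1)$ has augmentation zero. Solving degree by degree, we find a unit $a$ with $\varphi(a)=0$. The relation $[\varphi,\Theta]=\Theta$ gives $\varphi(\vartheta'a)=\vartheta'a$, that is, $\partial(a^{-1}\vartheta'a)=a^{-1}\vartheta'a$. So $Z_\Phi(a^{-1}\vartheta'a)$ is linear in $e_0$ and $e_1$. Its coefficients can be read off in $M'_1$, which is the extension given by the Kummer classes of $g(u)$ and $1-g(u)$. By (3), we conclude that
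\[
\tau Z\big(g\,\vartheta^{(4)}_n\big)=\tau\Big(\Big(\frac{d\log g}{d\log u}\,e_0+\frac{d\log(1-g)}{d\log u}\,e_1\Big)^4\Big).
\]
The linear combination on the right is
\[
p\Big(e_0+\frac{u^p}{u^p-1}e_1\Big)\ \text{ if } g=h,\qquad e_0+\frac{\zeta u}{\zeta u-1}e_1\ \text{ if } g=h_\zeta .
\]

The coefficients of the fourth powers of these elements span a finite-dimensional $\QQ_p$-subspace of $F$ which does not depend on $n$. Substituting $u=e^\theta$ and applying $[\theta^{-2}]$ defines a $\QQ_p$-valued linear form on this subspace. It kills the coefficients coming from $h_\zeta$ with $\zeta\neq1$, which have no pole at $u=1$. By the Hahn--Banach theorem it extends to a bounded linear form $\sC\to\QQ_p$. We obtain $\eta_n$ by applying this form to the coefficients of $\vartheta^{(4)}_n$.
\end{proof}

\section{Homology cylinders and differential operators}

\subsection{The operator of a cylinder}

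In this section, homology spheres are integral. Let $U$ be a zero-framed knot in a homology sphere, and let $A$ be a framed link, possibly empty, in its exterior $Q$. Define a function $P_Q$, with values in diagrams on $A$, by
\[
Z(A\cup U)=\nu\,\Upsilon(P_Q).
\]
For $A$ empty, $P_Q=f_U$. To \emph{insert} $Q$ along a framed knot $K$ is to replace a tubular neighbourhood of $K$ by $Q$. The meridian of $U$ is glued to the parallel of $K$, and the parallel of $U$ to the meridian of $K$.

\begin{lem}\label{lem:insert}
Let $K$ be a component of a framed link in a homology sphere. The effect on $Z$ of inserting $Q$ along $K$ is to colour $K$ by $P_Q$.

If $A$ is the closure of a framed braid $\beta$ and $U$ is its axis, then $P_Q$ is the closure of $e^xZ(\beta)$, with $e^x$ placed on every strand. Here $Z(\beta)$ may be computed with any associator.
\end{lem}

\begin{proof}
We can obtain $Q$ from a solid torus by surgery on a link $C$ whose components are null-homologous in the solid torus. Let $T$ be the tangle obtained by cutting $A\cup C$ along a meridian disk. We use an even associator and the parallel formula of \cite{LM97}. It says that forming the satellite of $K$ with pattern $A\cup C$ has the effect of colouring $K$ by the closure of $e^xZ(T)$. This closure has no strut joining $x$ to $C$, so colouring commutes with Gaussian integration along $C$. Hence insertion of $Q$ acts by colouring with a function which depends only on $Q$ and $A$. Taking $K$ to be a component of the Hopf link, we see from Theorem \ref{thm:wheels}(3) that this function is $P_Q$.

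The second assertion is the case where $C$ is empty. A change of associator conjugates $Z(\beta)$ by a series of diagrams \cite{LM96}. Such a series commutes with $e^x$, so the closure is unchanged.
\end{proof}

A \emph{cylinder} $X$ is the exterior of a zero-framed two-component link $A\cup U$ of linking number $1$ in a homology sphere. Both boundary tori have a basis $(\mu,\lambda)$, where $\mu$ is the meridian of $U$ or the parallel of $A$, and $\lambda$ is the meridian of $A$ or the parallel of $U$. In other words, $X$ is a homology cylinder over the torus. The product $XX'$ is obtained by inserting $X'$ along the component $A$ of $X$. We may also \emph{twist} $X$, by applying the same mapping class to both bases.

Diagrams without struts, with legs labelled $x$ and $\partial$, are invariant differential operators. Let $\cD$ be the algebra of these operators, two of them being identified when they agree on $\tr e^x$. They then agree on all invariant functions. We define $\rho(X)\in\cD$ by
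\[
\rho(X)(\Omega\,\tr e^x)=\Omega\,P_X .
\]
If $\rho(X)=\sigma(x,\partial)$, with derivatives on the right, Theorem \ref{thm:wheels} rewrites this as
\begin{equation}\label{eq:symmetric}
Z(A\cup U)=c_0\cdot(\Upsilon_x\otimes\Upsilon_y)\big(e^{\langle x,y\rangle}\sigma(x,y)\big),
\end{equation}
where $x$ and $y$ label the legs on $U$ and $A$, and $c_0$ is the constant with $\nu=c_0\Upsilon(\Omega)$. Let $\dagger$ be the anti-automorphism of $\cD$ which exchanges $x$ and $\partial$.

\begin{prop}\label{prop:rho}
The map $\rho$ has the following properties.
\begin{enumerate}
\item $\rho(XX')=\rho(X)\rho(X')$.
\item $\Omega f_U=\rho(X)(\Omega)$ and $\Omega f_A=\rho(X)^\dagger(\Omega)$.
\item Twisting $X$ by a Dehn twist along $\lambda$, respectively $\mu$, conjugates $\rho(X)$ by $e^{\pm\Delta/2}$, respectively $e^{\pm\langle x,x\rangle/2}$. The signs depend only on the sense of the twist.
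\end{enumerate}
\end{prop}

\begin{proof}
Part (1) follows from Lemma \ref{lem:insert}. Forgetting $A$ amounts to colouring it by $1$, which gives the first half of (2).

A twist along $\lambda$ changes the framing of $A$ by $\mp1$ and then inserts the result along the core of a solid torus with framing $\pm1$. By Lemma \ref{lem:insert}, it conjugates $\Omega^{-1}\rho(X)\Omega$ by $e^{\pm\sL/2}$, where $\sL$ is the Casimir element acting by left-invariant vector fields in the coordinates $e^x$. For an invariant function $f$, we deduce from \eqref{eq:invariance} and the Campbell--Hausdorff formula that
\begin{equation}\label{eq:second}
\frac{\partial^2}{\partial s\,\partial t}f(e^xe^{s\alpha}e^{t\alpha'})\Big|_{s=t=0}=\Big\langle H_f\,\frac{b}{1-e^{-b}}\,\alpha,\ \alpha'\Big\rangle .
\end{equation}
Taking the trace gives $\sL f=\Delta f+2\langle\nabla V,\nabla f\rangle$. By Theorem \ref{thm:wheels}(2), $\Omega\sL\Omega^{-1}$ thus differs from $\Delta$ by a constant. This proves the first half of (3).

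By \eqref{eq:symmetric}, exchanging $A$ and $U$ replaces $\rho(X)$ by $\rho(X)^\dagger$. It also exchanges $\mu$ and $\lambda$. The remaining statements follow.
\end{proof}

Here is our main supply of cylinders. Take a framed pure braid $\beta$ with strands $0,\dots,r$, the strand $0$ having framing zero. Let $A$ be the closure of the strand $0$, let $U$ be the axis, and insert the exteriors of knots $J_1,\dots,J_r$ along the other strands. By Lemma \ref{lem:insert}, the resulting cylinder $X$ satisfies
\begin{equation}\label{eq:braid}
\rho(X)(\Omega\psi)=\Omega\cdot\big(Z(\beta)(\psi\otimes f_{J_1}\otimes\dots\otimes f_{J_r})\big)\big|_{\text{diagonal}} .
\end{equation}
In this formula a chord $t_{ij}$ acts by contracting a left-invariant derivative on the $i$-th factor with one on the $j$-th factor.

\subsection{Tempered pairs}

For a cylinder $X$, let $\widetilde X$ be the exterior of the preimage of $A\cup U$ in the $p$-fold cyclic cover branched along $A$. Its boundary bases project to $(\mu,p\lambda)$. We call $X$ \emph{good} if $\widetilde X$ is again a cylinder. Products of good cylinders are good, and $\widetilde{XX'}=\widetilde X\widetilde X'$.

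\begin{defn}
A pair $(\cO,\cO')\in\cD\times\cD$ is \emph{tempered} if there are integers $d_n=o(n)$ such that, for each $n$, the pair $p^{d_n}(\cO,\cO')$ is congruent modulo $\equiv_n$ to a $\ZZ_p$-linear combination of pairs $(\rho(X),\rho(\widetilde X))$ with $X$ good.

Similarly, a series $f\in\cB$ of connected diagrams is \emph{tempered} if $p^{d_n}f$ is congruent to a $\ZZ_p$-linear combination of series $\log f_J$, for knots $J$ in homology spheres.
\end{defn}

We shall often differentiate polynomial families. If a polynomial $q$ of degree $\leq d$ takes its values at the positive integers in a $\ZZ_p$-module $\Lambda$, then it does so at all integers. Newton's formula
\begin{equation}\label{eq:newton}
q'(0)=\sum_{j=1}^d\frac1j\sum_{i=0}^j(-1)^{i-1}\binom ji q(i)
\end{equation}
then shows that $q'(0)\in p^{-\lfloor\log_pd\rfloor}\Lambda$. All our families have degree $O(n)$ modulo $\equiv_n$, so this loss is harmless.

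\begin{prop}\label{prop:tempered}
The following statements hold.
\begin{enumerate}
\item Tempered pairs form a $\QQ_p$-algebra. It is stable under the derivations $(\ad\Delta,p^{-1}\ad\Delta)$ and $(\ad E,\ad E)$.
\item If $f$ is tempered, then so is the pair of multiplication operators $(f,pf)$.
\item If $f\in\cB$ is connected and some pair $(f,\cO')$ is tempered, then $f$ is tempered.
\item The series $E^jV$ is tempered for every $j\geq2$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Stability under products follows from Proposition \ref{prop:rho}(1). Twisting $X$ along $\lambda$ $pm$ times twists $\widetilde X$ along $\lambda$ $m$ times. Twisting $X$ along $\mu$ $m$ times twists $\widetilde X$ along $\mu$ $pm$ times. By Proposition \ref{prop:rho}(3), the resulting pairs are polynomials in $m$, of degree $\leq 3n$ modulo $\equiv_n$. Applying \eqref{eq:newton}, we get stability under $(p\ad\Delta,\ad\Delta)$ and $(\ad\langle x,x\rangle,p\ad\langle x,x\rangle)$. Their commutator is $4p(\ad E,\ad E)$.

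(2) Take the trivial braid on two strands and insert the connected sum of $m$ copies of a knot $J$. This gives the pair $(f_J^m,f_J^{pm})$. Now differentiate at $m=0$.

(3) By Proposition \ref{prop:rho}(2), the connected part of $\Omega^{-1}\rho(X)(\Omega)$ is $\log f_U$. The same linear operation sends the multiplication by $f$ to $f$.

(4) Let $t$ be the diagram with one chord on a circle, and let $\psi^c$ be the operator given by $\psi^c\chi(f(x))=\chi(f(cx))$. The cabling formula \cite{BLT} gives, for the zero-framed torus knot $T_{c,c'}$,
\[
Z(T_{c,c'})=e^{-cc't/2}\,\psi^c\big(\nu\,e^{c't/2c}\big).
\]
Modulo $\equiv_n$, the series $q(c,c')=\log f_{T_{c,c'}}$ is therefore a polynomial in $c^{\pm1}$ and $c'$ of degree $O(n)$. It is symmetric, so it is a polynomial in $c$ and $c'$. Theorem \ref{thm:wheels} shows that $q(c,0)=V(cx)-V(x)$ up to a constant. The integers $1+mm'$ and $m'$ are coprime, and the mixed derivative of $q(1+mm',m')$ at $m=m'=0$ is $EV$ up to a constant. This series is thus tempered. By (1), (2) and (3), the operator $E$ preserves tempered series, and it kills constants.
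\end{proof}

We now bring in Theorem \ref{thm:sen}. A loop in $\CC\smallsetminus\{0,1\}$ defines a pure braid on three strands. The strand $0$ stays at $0$, the strand $1$ follows the loop, and the strand $2$ stays at $1$. We frame the last two strands by the radial direction. The Kontsevich integral of this braid is obtained from $Z_\Phi$ by the substitution
\[
e_0=t_{01}+\tfrac12t_{11},\qquad e_1=t_{12}.
\]
For connected $f,g\in\cB$ without struts and a word $w$ in $e_0,e_1$, we define $\tau_{f,g}(w)\in\cD$ by
\[
\tau_{f,g}(w)(\Omega\psi)=\Omega\cdot\big(w(\psi\otimes f\otimes g)\big)\big|_{\text{diagonal}},
\]
and we put $\cG(f,g)=\tau_{f,g}(\Gamma)$.

\begin{prop}\label{prop:gaudin}
If $f$ and $g$ are tempered, then the pair $(\cG(f,g),\,p^{-1}\cG(f,g))$ is tempered.
\end{prop}

\begin{proof}
By bilinearity, it is enough to treat $f=\log f_J$ and $g=\log f_{J'}$, with denominators independent of the knots $J$ and $J'$.

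A word of length $j$ has at least $j$ endpoints on the strand $1$. Each time $\chi^{-1}$ merges two legs it creates a vertex, and each non-zero diagram in $f$ has at least as many vertices as legs. So all terms of $\tau_{f,g}(w)$ have at least $j$ vertices. Together with Lemma \ref{lem:insert}, this shows that $\tau=\tau_{f,g}$, taken modulo $\equiv_n$, is an admissible trace of order $n$.

For $\gamma\in\Pi$, let $X$ be the cylinder obtained from the braid $h\gamma$ by inserting the connected sum of $m$ copies of $J$ along the strand $1$ and of $m'$ copies of $J'$ along the strand $2$. The preimage of this braid under $u\mapsto u^p$ is a radially framed pure braid. Its strands are at $0$, at the points $\zeta$ and along the loops $\zeta'\gamma$, where $\zeta$ and $\zeta'$ range over the $p$-th roots of unity. The cover $\widetilde X$ is obtained from it by inserting the same knots along all the lifts. In particular, $X$ is good.

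By \eqref{eq:braid}, the coefficient of $mm'$ in $\rho(X)$ is $\tau Z(h\gamma)$. In $\rho(\widetilde X)$ it is a sum over the choices of one lift of each of the strands $1$ and $2$, the other lifts being deleted. A rotation identifies the braid $(0,\zeta'\gamma,\zeta)$ with $h_{\zeta'/\zeta}\gamma$. So the coefficient of $mm'$ in $(\rho(X),\rho(\widetilde X))$ is
\[
\Big(\tau Z(h\gamma),\ p\sum_{\zeta^p=1}\tau Z(h_\zeta\gamma)\Big).
\]
We extend this linearly in $\gamma$ and evaluate at $\eta_n$. By Theorem \ref{thm:sen}, the result is $(p^2\tau(\Gamma),p\,\tau(\Gamma))$.
\end{proof}

\section{Main theorem}

This section is devoted to the following statement, from which the results of the introduction will be deduced.

\begin{thm}\label{thm:main}
There is a connected series $N\in\cB$, having non-zero components with arbitrarily many legs, such that the pair $(0,N)$ is tempered.
\end{thm}

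We describe differential operators by their Weyl symbols, which are functions of $(x,\xi)$. The operator with symbol $e^{\langle k,x\rangle}q(\xi)$ sends $e^{\langle k_0,x\rangle}$ to $q(k_0+k/2)e^{\langle k_0+k,x\rangle}$. An operator is formally self-adjoint if and only if its symbol is even in $\xi$.

Our symbols are multilinear in two or three functions, and we record them as polynomials in variables $y_i$ and $z_{ij}$. The variable $y_i$ differentiates the $i$-th function along $\xi$. The variable $z_{ij}$ contracts a derivative of the $i$-th function with a derivative of the $j$-th one. On exponentials $e^{\langle k_i,x\rangle}$, this means $y_i=\langle k_i,\xi\rangle$ and $z_{ij}=\langle k_i,k_j\rangle$. Put
\[
W=E^2V .
\]
When all three functions are equal to $W$, the indices may be permuted, and we abbreviate
\begin{gather*}
\mathsf a=z_{13}z_{23}y_3^2,\qquad \mathsf b=z_{13}z_{23}y_1y_3,\qquad \mathsf c=z_{13}z_{23}y_1^2,\\
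\mathsf d=z_{13}^3z_{23},\qquad \mathsf e=z_{12}^2z_{13}z_{23}.
\end{gather*}

\begin{lem}\label{lem:lie}
Let $W_j=(\frac12\ad\Delta)^jW$ and
\[
\cL=\tfrac56[[W_4,W_0],W_0]+3[[W_3,W_1],W_0]-[[W_3,W_0],W_1].
\]
The symbol of $\cL$ is $4\mathsf a+12\mathsf b+12\mathsf c+\frac23\mathsf d+3\mathsf e$. The same formula holds for any function $W$ on a metrized vector space.
\end{lem}

\begin{proof}
The operator $W(s)=\sum_j s^jW_j/j!$ has symbol $W(x+s\xi)$. By the Weyl relations, the symbol of $[[W(s_1),W(s_2)],W(s_3)]$ is
\[
4\sinh\frac{(s_1-s_2)z_{12}}2\,\sinh\frac{(s_1-s_3)z_{13}+(s_2-s_3)z_{23}}2\;e^{s_1y_1+s_2y_2+s_3y_3}.
\]
Extracting the coefficients of $s_1^4$, $s_1^3s_2$ and $s_1^3s_3$, we find the symbols
\begin{align*}
[[W_4,W_0],W_0]&:\quad 12\mathsf a+2\mathsf d,\\
[[W_3,W_1],W_0]&:\quad -3\mathsf a+6\mathsf b+3\mathsf c-\tfrac34\mathsf d+\tfrac34\mathsf e,\\
[[W_3,W_0],W_1]&:\quad -3\mathsf a+6\mathsf b-3\mathsf c-\tfrac54\mathsf d-\tfrac34\mathsf e.\qedhere
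\end{align*}
\end{proof}

We turn to the operator $\cG(f,g)$. Write $e^\theta/(e^\theta-1)=\frac12+\varepsilon$, so that $\varepsilon=\theta^{-1}+\theta/12+\cdots$ is odd in $\theta$. Among the powers $1,\varepsilon,\dots,\varepsilon^4$, the only ones not killed by $[\theta^{-2}]$ are
\begin{equation}\label{eq:eps}
[\theta^{-2}]\,\varepsilon^2=1,\qquad[\theta^{-2}]\,\varepsilon^4=\tfrac13 .
\end{equation}
Put $D=t_{01}+\frac12t_{11}+\frac12t_{12}$. Then $\Gamma=[\theta^{-2}](D+\varepsilon t_{12})^4$ is the sum of $\frac13t_{12}^4$ and of the six orderings of $D,D,t_{12},t_{12}$. In particular, $\cG(f,g)$ has order at most $2$ and is a series of connected diagrams.

\begin{lem}\label{lem:symbol}
The operator $\cG(f,g)$ is formally self-adjoint. Modulo diagrams containing $[x,\xi]$, its principal symbol is
\begin{equation}\label{eq:principal}
6z_{12}^2y_1^2-z_{13}z_{23}\big(12y_1^2+12y_1y_3+4y_3^2\big).
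\end{equation}
Here the first term is applied to $(f,g)$ and the second to $(f,g,V)$.
\end{lem}

\begin{proof}
The Haar measure is $\Omega^2dx$. So we have to see that the integral over the group of $\psi'\cdot\Gamma(\psi\otimes f\otimes g)$ is symmetric in $\psi$ and $\psi'$, using only integration by parts. Give $\psi'$ the index $\infty$. Integration along the diagonal kills the image of the diagonal action of the Lie algebra, and the $t_{ij}$ commute with this action. We may therefore substitute $t_{01}=-t_{11}-t_{12}-t_{1\infty}$ throughout. This turns $D$ into $-(t_{1\infty}+\frac12t_{11}+\frac12t_{12})$. Since $\Gamma$ is even in $D$, the symmetry follows.

To find the principal symbol, we replace $D$ by the action of $\xi$ on $f$. We get $24$ times the part of degree $2$ in $\xi$ of the function $S(x,\xi)$, defined as the coefficient of $\varepsilon^2$ in $\exp(\xi+\varepsilon t_{12})(f\otimes g)$. We compute modulo $[x,\xi]$, and put $b'=\ad(x+\xi)$. Then $b$ and $b'$ commute with each other and with $H_f(x+\xi)$ and $H_g(x)$. Duhamel's formula, the invariance of $f$ under conjugation and \eqref{eq:second} give
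\[
S=\tr\Big(H_f(x+\xi)\,H_g(x)\,\frac{b'}{1-e^{-b'}}\,\frac{b}{e^{b}-1}\int_0^1(1-t)e^{-t(b'-b)}dt\Big).
\]
The Hessians are symmetric and $b,b'$ are skew. By transposition, we may thus replace the function of $(b,b')$ in this formula by its even part, which is
\[
\frac{bb'\sinh((b'-b)/2)}{4(b'-b)\sinh(b/2)\sinh(b'/2)}=\frac12-\frac{bb'}2\int_0^1v''(b+t(b'-b))\,dt .
\]
Using \eqref{eq:invariance} and the definition of $V$, we obtain
\begin{equation}\label{eq:S}
S=\tfrac12\tr\big(H_f(x+\xi)H_g(x)\big)-\int_0^1\big\langle H_V(x+t\xi)\nabla f(x+\xi),\nabla g(x)\big\rangle\,dt .
\end{equation}
Expanding to second order in $\xi$ gives \eqref{eq:principal}.
\end{proof}

Let $\sigma_c$ be the dilation $f(x)\mapsto f(cx)$, and put
\[
\cG_c=c^8\,\sigma_c\circ\cG(\sigma_c^{-1}W,\sigma_c^{-1}W)\circ\sigma_c^{-1},\qquad \cG''=\Big(c\frac{d}{dc}\Big)^2\cG_c\,\Big|_{c=1}.
\]
Thus $\cG''$ is a finite linear combination of operators $(\ad E)^i\,\cG(E^jW,E^kW)$.

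\begin{prop}\label{prop:function}
In $\cD$, the operator $\cG''+\cL$ is the multiplication by a connected series $N\in\cB$.
\end{prop}

\begin{proof}
The polynomial \eqref{eq:principal} is homogeneous of degree $4$, and each of its variables has weight $-2$ under dilation. So the principal symbol of $\cG_c$ is given by \eqref{eq:principal} with $f=g=W$ and with $V$ replaced by $\sigma_cV$. Since $E^2V=W$, the principal symbol of $\cG''$ is $-(4\mathsf a+12\mathsf b+12\mathsf c)$ modulo $[x,\xi]$.

By Lemmas \ref{lem:lie} and \ref{lem:symbol}, the operator $\cG''+\cL$ is self-adjoint of order at most $2$. We can therefore write it as $\operatorname{div}\circ B\circ\nabla+N$, with $B$ symmetric and $N$ connected. Its principal symbol $\langle B\xi,\xi\rangle$ has the form $\langle b\xi,B'\xi\rangle$ for some series $B'$ of diagrams with two extra legs. As $b$ commutes with $B'$, we get $2B=(B'^{T}-B')\,b$. Hence $B\nabla\psi=0$ for every invariant function $\psi$, in particular for $\psi=\tr e^x$.
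\end{proof}

It remains to see that $N$ is not trivial. For this we evaluate diagrams in $\mathfrak{sl}_3$, where all our series converge near the origin. Let $\mathfrak t$ be the real Cartan subalgebra and $\pi$ the product of the positive roots. An invariant operator acts on the restrictions to $\mathfrak t$ of invariant functions. Its \emph{radial part} is the conjugate of this action by $\pi$. Taking radial parts respects products, adjoints and conjugation by dilations. It restricts principal symbols to $\mathfrak t\times\mathfrak t$, and it sends $\Delta$ to the Laplacian of $\mathfrak t$. Until the end of this section, contractions, Hessians and traces are those of $\mathfrak t$. Put
\[
\delta=\pi\Omega=\prod_{\alpha>0}2\sinh(\alpha/2),\qquad R=\log\delta .
\]
By the Weyl denominator formula, $\delta$ is a linear combination of exponentials $e^{\langle k_0,x\rangle}$ in which all the vectors $k_0$ have the same squared length $\varrho$.

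\begin{lem}\label{lem:radial}
The radial part of $\cG(f,g)$ has symbol
\begin{multline*}
6z_{12}^2y_1^2+\tfrac13z_{12}^4-\tr\big([H_R,H_f][H_R,H_g]\big)\\
-z_{13}z_{23}\Big(12y_1^2+12y_1y_3+4y_3^2+z_{12}(z_{12}+z_{13}+z_{23})+\tfrac13(z_{13}^2+z_{23}^2)\Big).
\end{multline*}
The first two terms are applied to $(f,g)$, and the second line to $(f,g,R)$.
\end{lem}

\begin{proof}
The root spaces contribute
\[
\sum_{\alpha>0}\frac{\alpha(\nabla f(x+\xi))\,\alpha(\nabla g(x))}{\alpha(x+\xi)\,\alpha(x)}
\]
to the first term of \eqref{eq:S}. This is what the second term gains when $V$ is replaced by $R=V+\log\pi$. So the two operators under comparison have the same principal symbol. Both are self-adjoint of order $2$, so they differ by a function. It is therefore enough to compare their values on $\delta$, which corresponds to $\psi=1$.

On $1\otimes f\otimes g$, every word containing $t_{01}$ vanishes. The operators $t_{11}$, $t_{22}$ and $t_{11}+2t_{12}+t_{22}$ commute. They act as $\sL=\delta^{-1}(\Delta-\varrho)\delta$ on $f$, on $g$ and on the restriction to the diagonal, respectively. So the value on $\delta$ is computed from the series
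\[
\mathcal F(r,s)=\delta\cdot e^{rt_{11}/2+st_{12}}(f\otimes g)=\delta\cdot e^{s\sL/2}\big(e^{(r-s)\sL/2}f\cdot e^{-s\sL/2}g\big)
\]
by taking $24$ times its part of degree $4$ in $(r,s)$, setting $r=1$ and $s=\frac12+\varepsilon$, and applying $[\theta^{-2}]$. The right-hand side is a series of bidifferential operators on a Weyl chamber, so we may take $f=e^{\langle k_1,x\rangle}$ and $g=e^{\langle k_2,x\rangle}$. We have
\[
e^{t\sL/2}e^{\langle k,x\rangle}=e^{\langle k,x\rangle+t\langle k,k\rangle/2}\,\delta(x+tk)/\delta(x),
\]
and it follows that
\[
\mathcal F=fg\;e^{sz_{12}+r\langle k_1,k_1\rangle/2}\;e^{s(\Delta-\varrho)/2}\big(e^{\Xi}\,\delta(x+rk_1)\big),
\]
where
\[
\Xi=R(x+rk_1+sk_2)-R(x+rk_1)-R(x+sk_1+sk_2)+R(x+sk_1).
\]
The lowest term of $\Xi$ is $-qR_{12}$, with $q=s(s-r)$ and $R_{12}=\langle H_Rk_1,k_2\rangle$. So only the terms $1$, $\Xi$ and $\Xi^2/2$ of $e^\Xi$ matter. After the substitution we have $q=\varepsilon^2-\frac14$, and \eqref{eq:eps} gives
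\[
[\theta^{-2}]\,q=1,\qquad[\theta^{-2}]\,q\varepsilon=0,\qquad[\theta^{-2}]\,q\varepsilon^2=\tfrac1{12},\qquad[\theta^{-2}]\,q^2=-\tfrac16 .
\]

The term $1$ is the value on $\delta$ of the operator with symbol $e^{(s-r/2)z_{12}+ry_1}$. It contributes $6z_{12}^2y_1^2+\frac13z_{12}^4$.

The term $\Xi$ is the value on $\delta$ of an operator which is linear in $R$. For $R=e^{\langle k_3,x\rangle}$ we have $\Xi=R\,(e^{sz_{23}}-1)(e^{rz_{13}}-e^{sz_{13}})$. Moreover, $(\Delta-\varrho)/2$ multiplies $R\,e^{\langle k_0,x\rangle}$ by
\[
\omega=\langle k_3,k_0+k_3/2\rangle=y_3-\tfrac12(z_{13}+z_{23}).
\]
The symbol of this operator is therefore
\[
-4\sinh\frac{sz_{23}}2\,\sinh\frac{(s-r)z_{13}}2\;e^{(s-r/2)z_{12}+ry_1+sy_3},
\]
and it contributes
\[
-z_{13}z_{23}\Big((z_{12}+y_3)^2+12(y_1+\tfrac12y_3)^2+\tfrac13(z_{13}^2+z_{23}^2)\Big).
\]
This is the second line of the statement plus $-2z_{12}z_{13}z_{23}\,\omega$. The extra operator multiplies $\delta$ by $-fg\,z_{12}\,\sL R_{12}$. Differentiating the identity $\Delta R+\langle\nabla R,\nabla R\rangle=\varrho$ twice, we find $\sL R_{12}=-2\langle H_R^2k_1,k_2\rangle$.

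Finally, the term $\Xi^2/2$ multiplies $\delta$ by $-2fg\,R_{12}^2$. The last two contributions add up to
\[
2fg\,\big(z_{12}\langle H_R^2k_1,k_2\rangle-R_{12}^2\big)=-\tr\big([H_R,H_f][H_R,H_g]\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $N$ be as in Proposition \ref{prop:function}. The operator $\cL$ involves three copies of $W$ and four applications of $\ad\Delta$. By Proposition \ref{prop:tempered}, the pair $(\cL,p^{-1}\cL)$ is tempered. By Propositions \ref{prop:tempered} and \ref{prop:gaudin}, so is $(\cG'',p^{-1}\cG'')$. Hence $(N,p^{-1}N)$ is tempered. Parts (3) and (2) of Proposition \ref{prop:tempered} then show that $(N,pN)$ is tempered too. Subtracting, we find that $(0,N)$ is tempered.

We now evaluate $N$ in $\mathfrak{sl}_3$. The radial part of $\cG_c$ is given by Lemma \ref{lem:radial} with $f=g=W$ and with $R$ replaced by $\sigma_cR$. The function $ER-EV$ is constant, and $E^2R=W$. So the radial part of $\cG''$ has symbol
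\[
-\big(4\mathsf a+12\mathsf b+12\mathsf c+\tfrac23\mathsf d+3\mathsf e\big)-2\tr\big([H_{EV},H_W]^2\big).
\]
Applying Lemma \ref{lem:lie} on $\mathfrak t$, we conclude that
\[
N|_{\mathfrak t}=-2\tr\big([H_{EV},H_W]^2\big).
\]

The homogeneous component $V_j$ of $V$ is a non-zero multiple of $\sum_{\alpha>0}\alpha^j$, for $j=2,4,6,\dots$. The Hessian of $V_2$ is scalar, so the lowest term of $[H_{EV},H_W]$ is $48[H_{V_4},H_{V_6}]$. For $\mathfrak{sl}_3$, the function $V_4$ is a multiple of $\langle x,x\rangle^2$. If this commutator vanished identically, $H_{V_6}x=5\nabla V_6$ would be proportional to $x$, and $V_6$ would be a function of $\langle x,x\rangle$. This is false: the root values $(1,1,2)$ and $(0,\sqrt3,\sqrt3)$ have the same sum of squares and different sums of sixth powers. Thus $[H_{EV},H_W]$ is a real skew matrix which is not identically zero, and $N|_{\mathfrak t}\neq0$.

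The function $N|_{\mathfrak t}$ is real analytic on $\mathfrak t$. It tends to zero along every ray inside a Weyl chamber, because $H_{EV}$ and $H_W$ do. So it is not a polynomial, and $N$ has non-zero components with arbitrarily many legs.
\end{proof}

\section{Some consequences}

We extend $z$ and $\tilde z$ linearly to $\ZZ_p$-linear combinations of knots.

\begin{prop}\label{prop:knots}
There are infinitely many linearly independent elements $\beta_1,\beta_2,\ldots$ of $\cB$ with the following property. For each $i$, there are integers $d_{i,n}=o(n)$ and $\ZZ_p$-linear combinations $\kappa_{i,n}$ of knots in $S^3$ such that
\[
z(\kappa_{i,n})\equiv_n0,\qquad\tilde z(\kappa_{i,n})\equiv_np^{d_{i,n}}\beta_i .
\]
\end{prop}

\begin{proof}
For $\cO\in\cD$, let $\operatorname{cl}(\cO)$ be the connected part of $\Omega^{-1}\cO^\dagger(\Omega)$, with the constant discarded. If $X$ is a good cylinder with link $A\cup U$, Proposition \ref{prop:rho}(2) gives $\operatorname{cl}\rho(X)=z(A)$ and $\operatorname{cl}\rho(\widetilde X)=\tilde z(A)$. By Proposition \ref{prop:transfer}, the element $\operatorname{cl}(\cO)$ therefore has the required property whenever $(0,\cO)$ is tempered.

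Given $j$, put $N'=E(E-1)\cdots(E-j)N$. This series is non-zero, all its diagrams have more than $j$ legs, and $(0,N')$ is tempered. Among the components of $N'$ with the fewest vertices, let $N_0$ be the one with the most legs, say $l$ legs. Let $\cO=(\frac12\ad\Delta)^lN'$. Then $(0,\cO)$ is tempered, and $\cO=l!\,N_0(\partial)$ up to terms with more vertices. Hence $\operatorname{cl}(\cO)=l!\,N_0$ up to terms with more vertices. The leading term $N_0$ has more than $j$ vertices, and $j$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorems A and B]
The first part of Theorem B is Proposition \ref{prop:continuity}.

Fix $k$. Choose linear forms $\ell_1,\dots,\ell_k$ on $\cB$, vanishing in high degrees, with $\ell_i(\beta_j)=0$ for $i\neq j$ and $\ell_i(\beta_i)=p^c$. By Proposition \ref{prop:continuity}, we can take $c$ so large that, for all $n$, the invariants $\ell_i\circ\tilde z$ define a homomorphism
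\[
\phi_n:G_n\otimes\ZZ_p\to(\ZZ/p^{m})^k,\qquad m=\lfloor n/(p-1)\rfloor .
\]
By Kontsevich's theorem, the classes of $\kappa_{1,2n},\dots,\kappa_{k,2n}$ in $G_n\otimes\ZZ_p$ are torsion. They thus generate a finite $p$-subgroup of $G_n$. For $n$ large, $\phi_n$ sends $\kappa_{i,2n}$ to $p^{c+d_{i,2n}}$ times the $i$-th basis vector. So this subgroup surjects onto $(\ZZ/p^{a_n})^k$, with
\[
a_n=m-c-\max_id_{i,2n}=\frac n{p-1}-o(n).
\]
A quotient of a finite abelian group is isomorphic to a subgroup, and Theorem A follows.

For the second part of Theorem B, take $k=1$, $\ell=\ell_1$ and $n=m(p-1)$. Any knot representing the class of $\kappa_{1,2n}$ in $G_n$ has the required properties when $m$ is large.
\end{proof}

\begin{proof}[Proof of Corollary C]
All groups are localized at $p$ in this proof. Suppose that $G_{s}\to G_{s-1}$ has a section for all $s>n$. Increasing $n$, we may assume that there is an element $\kappa\in G_n$ of finite order $p^a$ with $\phi_n(\kappa)\neq0$. For every $s>n$, it lifts to an element $\kappa'\in G_s$ of the same order. Then $\phi_s(\kappa')$ is killed by $p^a$, so it is divisible by $p^{\lfloor s/(p-1)\rfloor-a}$. Since $\phi_s(\kappa')$ reduces to $\phi_n(\kappa)$, this is absurd for $s$ large.

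Now let $\Phi_s$ be the kernel of $G_s\to G_{s-1}$, a quotient of $\cA^I_s$. For every finite cyclic $p$-group $C$ we have
\[
|\Hom(G_n,C)|\leq\prod_{s\leq n}|\Hom(\Phi_s,C)|\leq\prod_{s\leq n}|\Hom(\cA^I_s,C)| .
\]
An isomorphism \eqref{eq:splitting} would force equality. Every homomorphism $\Phi_s\to C$ with $s\leq n$ would then extend to $G_s$. For finitely generated $\ZZ_{(p)}$-modules, this means that $\Phi_s$ is a direct summand of $G_s$ for all $s\leq n$. By the first part, this fails when $n$ is large.
\end{proof}

\end{document}
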